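# Stable type II blowup without symmetry for energy supercritical wave maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider wave maps from $\mathbb R^{1+d}$ into a sufficiently elongated ellipsoid of revolution, in any supercritical dimension $d\ge3$. We exhibit an open set of smooth data, subject to no symmetry, whose solutions blow up at a single point by concentrating a translated, rotated and Lorentz boosted harmonic map at the type II rate
$$\lambda(t)\sim c\,(T-t)^{1/\gamma},\qquad 0<\gamma<1 .$$
The proof rests on a priori estimates which are uniform in the size of the bubble. They are obtained by centring each sphere separately and commuting with time derivatives only. They show that $\lambda^\gamma$ follows a linear wave, so that blowup corresponds to a simple zero of that wave.

## 1. Introduction.

A map $\Phi$ from $\mathbb R^{1+d}$ into a closed Riemannian manifold $N$ is a wave map if it is a critical point of the action $\frac12\iint|\partial_t\Phi|^2-|\nabla\Phi|^2$, that is, if
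$$D_t\partial_t\Phi=\sum_{j=1}^dD_j\partial_j\Phi. \tag{1.1}$$
The rescaling $\Phi(t/\lambda,x/\lambda)$ multiplies the energy by $\lambda^{d-2}$, so the problem is critical for $d=2$ and supercritical for $d\ge3$. Smooth data launch a unique smooth solution. It has finite speed of propagation, depends on the data in a locally Lipschitz way in high Sobolev norms, and persists as long as its first derivatives are bounded [SS]. A singularity at time $T$ is of type I if $(T-t)\|\partial\Phi(t)\|_{L^\infty}$ stays bounded, and of type II otherwise.

For $d=2$, equivariant solutions concentrating a harmonic sphere were constructed in [KST, RS, RR]. Those of [RR] are stable within their symmetry class. Krieger, Miao and Schlag [KMS] proved stability of some of the finite regularity solutions of [KST] under a class of non-equivariant perturbations. Colbrook [Cb] recently constructed bubbling solutions for general targets.

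For $d\ge3$ and $N=\mathbb S^d$ there is an explicit self-similar solution [Sh, BB], which numerical studies single out as the generic blowup profile [BCT, BB]. Its corotational stability is known [Do, Gl], also for slightly perturbed spheres [DSW]. Donninger and Moscatelli [DM] proved its stability without symmetry. All of these singularities are of type I.

Supercritical type II blowup was constructed by Ghoul, Ibrahim and Nguyen [GIN] for corotational maps into $\mathbb S^d$, $d\ge7$. Their solutions concentrate a harmonic map $Q$ at the rates $(T-t)^{\ell/\gamma}$. Here $r^{-\gamma}$ is the rate at which $Q$ approaches the equator, and $\ell>\gamma$ is an integer. Since $\gamma>1$, each solution has $\ell-1\ge1$ unstable directions even within the symmetry class. The earlier constructions for the Schrödinger equation [MRR] and the semilinear wave equation [Co1] are likewise radial and have unstable directions. Nonradial constructions are known for the heat equation [Co2, CMR].

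This leaves two questions for supercritical wave maps. Does type II blowup survive outside symmetry, and can it be stable? We answer both affirmatively, in every supercritical dimension including $d=3$.

Our target is the ellipsoid
$$N_a=\{X\in\mathbb R^{d+1}:X_1^2+\dots+X_d^2+a^{-2}X_{d+1}^2=1\},\qquad a\ge1,$$
a classical example in the theory of harmonic maps [Ba]. If $u$ is the distance to the north pole, its metric is $du^2+g(u)^2d\omega^2$, and its equator is $\{u=u_*\}$ with $g(u_*)=1$. We always use the conformal chart
$$\Phi=\exp\Big(\int_{u_*}^u\frac{du'}{g(u')}\Big)\,\omega\in\mathbb R^d .$$
It omits only the south pole and sends the equator to the unit sphere. Set
$$\kappa=\frac{d-1}{a^2},\qquad\gamma=\frac12\Big(d-2-\sqrt{(d-2)^2-4\kappa}\Big).$$
For $a=1$ this is the exponent of [GIN], and $\gamma\to0$ as $a\to\infty$. For large $a$ there is a harmonic map (Lemma 2.1)
$$Q(y)=q(|y|)\frac y{|y|},\qquad\nabla Q(0)=I,\qquad q(r)=1-Ar^{-\gamma}(1+o(1)),\quad A>0 .$$
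For $|v|<1$, let $\Gamma_v$ be the linear map which fixes $v^\perp$ and multiplies $v$ by $(1-|v|^2)^{-1/2}$. Then $R\,Q(\Gamma_v(x-z-tv)/\lambda)$ solves (1.1) for all $R\in SO(d)$, $z\in\mathbb R^d$ and $\lambda>0$. By smooth data we mean pairs in $H^\infty(\mathbb R^d,\mathbb R^d)^2$.

**Theorem 1.1 (Stable type II blowup).** *For each $d\ge3$ there is $a_0(d)$ such that, for all $a\ge a_0(d)$, we have $0<\gamma<1$ and the following holds. There is a set $\mathcal O$ of smooth data which is open for the $H^{4d}\times H^{4d-1}$ norm and contains compactly supported data. Every wave map into $N_a$ with data in $\mathcal O$ is smooth on $[0,T)\times\mathbb R^d$ for some finite $T$, and there are $C^1$ functions $\lambda(t)>0$, $z(t)\in\mathbb R^d$, $R(t)\in SO(d)$ with these properties.*

*(i) The functions $z$, $v=\dot z$ and $R$ have limits at $T$, with $|v(T)|<1$, and for some $c>0$,*
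$$\lambda(t)=c\,(T-t)^{1/\gamma}(1+o(1)).$$

*(ii) For $|x-z(t)|\le\frac12$, with $\varrho=\lambda(t)+|x-z(t)|$,*
$$\Phi(t,x)=R(t)\,Q\Big(\frac{\Gamma_{v(t)}(x-z(t))}{\lambda(t)}\Big)+\Xi(t,x),\qquad|\Xi|+\varrho|\nabla\Xi|+\varrho|\partial_t\Phi+v\cdot\nabla\Phi|\lesssim\varrho^{1/d}.\tag{1.2}$$

*(iii) We have $\|\partial\Phi(t)\|_{L^\infty}\simeq(T-t)^{-1/\gamma}$, while $\partial\Phi$ stays bounded outside any neighbourhood of $z(T)$. In particular the blowup is of type II.*

Theorem 1.1 follows from a description of how a small bubble responds to an incoming wave. Let $\zeta\in C^\infty(\mathbb R)$ vanish on $(-\infty,\frac18]$, let $n_*=d-2\gamma$, and put
$$h(t,r)=c_*\int_{-1}^1\zeta(t+rs)(1-s^2)^{\frac{n_*-3}2}ds,$$
where $c_*$ is chosen so that $h(t,0)=\zeta(t)$. By the Euler–Poisson–Darboux formula, $h$ is a radial free wave in dimension $n_*$. Let $F_0,F_1\in C_c^\infty(\mathbb R^d,\mathbb R^d)$ vanish for $|x|\le\frac18$. We call $\vec F=(F_0,F_1)$ an *incoming wave with signal $\zeta$* if, for $r\le1$ and $i=0,1$, the mean of $F_i\cdot x/|x|$ over $\{|x|=r\}$ equals $r^{-\gamma}\partial_t^ih(0,r)$. Every $\zeta$ is the signal of some $\vec F$, and no symmetry is required of $\vec F$.

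Let $\chi$ be the cutoff fixed below and let $L_*=L_*(d,a)$ be large. We consider
$$\vec\Phi_\epsilon=\big(\chi(x/L_*)\,Q(x/\lambda_\epsilon)+\epsilon F_0,\ \epsilon F_1\big),\qquad A\lambda_\epsilon^\gamma=\epsilon .$$

**Theorem 1.2 (The scale follows a linear wave).** *Let $d\ge3$, $a\ge a_0(d)$, and let $\vec F$ be an incoming wave with signal $\zeta$. For small $\epsilon$ there is an $H^{4d}\times H^{4d-1}$ neighbourhood $\mathcal O_\epsilon$ of $\vec\Phi_\epsilon$ among smooth data with the following property. Each solution with data in $\mathcal O_\epsilon$ is smooth and satisfies (1.2) on an interval $[0,T)$, $T\le\frac14$, and either $T=\frac14$ or $\lambda(t)\to0$ as $t\to T$. Moreover, uniformly over $\mathcal O_\epsilon$,*
$$\big\|\epsilon^{-1}A\lambda^\gamma-(1-\zeta)\big\|_{C^1([0,T))}\to0\quad\text{as }\epsilon\to0.\tag{1.3}$$

**Remark 1.3.** The rate in Theorem 1.1 is the case $\ell=1$ of the quantized rates, which the condition $\ell>\gamma$ excludes for the sphere. We know of no earlier example of an open set of data, without symmetry, on which a supercritical wave equation blows up by concentrating a stationary solution. Thus stable blowup of supercritical wave maps need not be self-similar, even for a real analytic target of positive curvature.

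**Remark 1.4.** The theorems do not cover the round sphere, and our $a_0(d)$ is far from optimal. Formal matching suggests that $\gamma<1$ is the relevant condition. We do not prove this.

**Remark 1.5.** Letting $t\to T$ in (1.2) shows that $\Phi(T)$ has a point defect at $z(T)$. Its tangent map is the boosted equator map $R\,\Gamma_vy/|\Gamma_vy|$.

**- Notation.** We write $r=|y|$, $\theta=y/r$, $\Lambda=y\cdot\nabla$, $\partial=(\partial_t,\nabla)$ and $B_L=\{r<L\}$. A dot is a time derivative, and $\bar f(r)$ is the mean of $f$ over the sphere of radius $r$. The radial cutoff $\chi\in C_c^\infty(B_1)$ satisfies $0\le\chi\le1$ and equals $1$ on $B_{1/2}$.

Given $\lambda>0$, we set $Q_\lambda=Q(\cdot/\lambda)$, $\rho=(r^2+\lambda^2)^{1/2}$, and
$$\|f\|_{X^m_b}^2=\sum_{j\le m}\int|\rho^{j-b}\nabla^jf|^2\frac{dy}{\rho^d},\qquad\|f\|_{(m)}^2=\sup_{y_0}\sum_{j\le m}\int_{|y-y_0|<\rho(y_0)/2}|\rho^j\nabla^jf|^2\frac{dy}{\rho^d}.$$
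The domain is $\mathbb R^d$ or $B_1$. We fix
$$k=2d,\qquad\nu=\frac1d,\qquad0<\beta\le\frac1{40d}.$$
The number $\beta$ depends only on $d$ and is chosen in Proposition 4.3. The number $a_0(d)$ is then defined by the requirement $\gamma<\beta$. In particular $\kappa<\frac1{40}$.

Constants $C_d,c_d$ depend only on $d$. Other constants may depend on $a$ and $\vec F$, but not on $\epsilon$, $\lambda$ or $t$.

**- Strategy of the proof.**

*(i) Centring.* Translations of the bubble produce the singular mode $\nabla Q\sim1/r$. For $d=3,4$ this mode also destroys the Hardy inequality for the linearized operator. We give each sphere of radius $r$ its own centre $Z(t,r)$. Only derivatives of $Z$ enter the action, and the second variation is coercive in the new variables.

*(ii) Time derivatives.* One expects $Q_\lambda\approx(1-A\lambda^\gamma r^{-\gamma})\theta$ with $\lambda^\gamma$ smooth in time, as in the matched asymptotics of [HV, Bi]. Each time derivative then costs only a factor $\rho^{-\gamma}$. For small $\gamma$, the $k$-th time derivative has bounded energy however small $\lambda$ is. Weighted elliptic estimates recover all other derivatives. No approximate solution is needed.

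*(iii) Local energy decay.* The energy estimate needs a small gain of integrability at the origin. A dilation multiplier gives this gain outside the core, with an exponent depending only on $d$. Inside the core, the qualitative RAGE theorem is enough.

*(iv) The law of the scale.* Since the estimates are uniform, we may let $\epsilon\to0$ and identify $\lambda^\gamma$.

Several ingredients have a history. Morawetz control of a high order energy was used for type II blowup in [Co1, GIN]. Combining time derivatives with elliptic estimates is classical [DH], and uniform estimates near a small moving body appear in [Hi]. The field $\psi$ of Section 2.2 is Alinhac's good unknown [Al]. The positivity argument of Appendix A follows the one for Ginzburg–Landau vortices [Mi, IN].

Section 2 studies the linearized operator. Section 3 proves the theorems assuming Proposition 3.3, which is proved in Section 4. The appendices contain the coercivity argument and the weighted inequalities.

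## 2. Structure of the linearized operator.

### 2.1. The harmonic map.

Put $f=(d-1)gg'$. Writing $g=\sin\vartheta$ and $du=(\cos^2\vartheta+a^2\sin^2\vartheta)^{1/2}d\vartheta$, we find
$$(gg')'=\frac{\cos^4\vartheta-a^2\sin^4\vartheta}{(\cos^2\vartheta+a^2\sin^2\vartheta)^2}.$$
Hence
$$0<g'\le1\ \text{ on }[0,u_*),\qquad f'\ge f'(u_*)=-\kappa=-\gamma(d-2-\gamma).\tag{2.1}$$
In our chart the metric is $\Omega(\Phi)|d\Phi|^2$ with $\Omega=g^2/|\Phi|^2$. The 2-jet of $\Omega$ on the unit sphere is bounded uniformly in $a\ge1$.

**Lemma 2.1 (Development of $Q$).** *There is a smooth harmonic map $Q=q(r)\theta$ with $q'(0)=1$ and $q'>0$. For some $A>0$ and every $j\ge0$,*
$$\Lambda^j(1-q)=A(-\gamma)^jr^{-\gamma}(1+o(1))\quad\text{as }r\to\infty.$$

*Proof.* With $s=\log r$, the equation is $u_{ss}+(d-2)u_s=f(u)$. Take the solution which is regular at $r=0$ and normalized by $q'(0)=1$. Put $\sigma=u_*-u$. As long as $\sigma>0$ we have $u_s>0$, and (2.1) gives
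$$(\partial_s+d-2-\gamma)(\sigma_s+\gamma\sigma)=\kappa\sigma-f(u)\ge0 .$$
Since $\sigma_s+\gamma\sigma\to\gamma u_*>0$ as $s\to-\infty$, the function $e^{\gamma s}\sigma$ increases. So $\sigma$ stays positive and decreases to $0$, because $f>0$ on $(0,u_*)$.

The point $\sigma=0$ is a stable node with exponents $\gamma<d-2-\gamma$. Therefore $e^{\gamma s}\sigma$ has a finite limit $A$, which is positive by monotonicity. The equation gives the asymptotics of the derivatives, and $1-q=\sigma+O(\sigma^2)$. ∎

The linearization of (1.1) at $Q$ is $\psi_{tt}+H\psi=0$. The Jacobi operator $H$ is the covariant Laplacian $D^*D$ plus a bounded potential, and it is self-adjoint on $L^2(\Omega(Q)dy)$. We write $\mathcal Q(\psi)=\langle H\psi,\psi\rangle$, and use the same symbols for $Q_\lambda$.

### 2.2. Centred variables.

Suppose that $y\mapsto y+Z(t,y)$ is a diffeomorphism, and represent $\Phi$ by the pair
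$$U=(\varphi,Z),\qquad\varphi(t,y)=\Phi(t,y+Z(t,y)).$$
For a pair $V=(\phi,Y)$ of $\mathbb R^d$-valued functions, set $\mathcal DV=\mathcal D_yV+\mathcal D_tV$, where
$$\mathcal D_yV=(\phi,\rho\nabla\phi,\nabla Y,0,0),\qquad\mathcal D_tV=(0,0,0,\rho\dot\phi,\dot Y).$$
The action of $\Phi$ equals $\iint\rho^{-2}\mathcal L(\mathcal DU)\,dy\,dt$, with
$$\mathcal L(\varphi,P,S,P_0,S_0)=\tfrac12\Omega(\varphi)\Big\{|P_0-P(I+S)^{-1}S_0|^2-|P(I+S)^{-1}|^2\Big\}\det(I+S).$$
Since $\mathcal L$ is quadratic in $(P,P_0)$, the expressions $\rho^{-2}\mathcal L^{(n)}(\mathcal DU)[\mathcal DV_1,\dots,\mathcal DV_n]$ do not depend on the choice of the positive function $\rho$.

A variation $V$ of $U$ changes $\Phi$ to first order by $\psi=\phi-\nabla\Phi\,Y$. If $\Phi$ is a wave map, then $U$ is critical under all compactly supported variations. Moreover the Hessians in the variables $V$ and $\psi$ agree, because a Hessian at a critical point is invariant under changes of variables.

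We use the Hessians at $Q_\lambda$ and at the equator map $\theta$:
$$J_Q=(Q_\lambda,\rho\nabla Q_\lambda,0,0,0),\qquad\mathbb L_Q=\mathcal L''(J_Q),\qquad\mathbb L_\infty=\mathcal L''(\theta,r\nabla\theta,0,0,0).$$
Note that $|\mathbb L_\infty|\le C_d$. For a field $\mathcal G$ with components $\mathcal G^\varphi,\mathcal G^P,\mathcal G^S,\mathcal G^{P_0},\mathcal G^{S_0}$, put
$$\operatorname{Div}\mathcal G=\rho^{-2}\mathcal G^\varphi-\operatorname{div}_y(\rho^{-1}\mathcal G^P).$$
With $\psi_V=\phi-\nabla Q_\lambda Y$, we obtain
$$-\int\rho^{-2}\mathbb L_Q[\mathcal D_yV,\mathcal D_yV]=\mathcal Q(\psi_V),\qquad\operatorname{Div}(\mathbb L_Q\mathcal D_yV)=-\Omega(Q_\lambda)H\psi_V,\tag{2.2}$$
the first identity being for compactly supported $V$.

We call $V$ *admissible* if $\bar\phi=0$ and $Y$ is radial. We have $\overline{\nabla Q}=\mathsf m I$, where
$$\mathsf m=\tfrac1d\big(q'+(d-1)q/r\big)>0,\qquad|\nabla^j\mathsf m^{\pm1}|\lesssim\langle r\rangle^{\mp1-j}.$$
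Hence every $\psi$ equals $\psi_V$ for exactly one admissible $V$. For $\lambda=1$ it is given by
$$Y=-\bar\psi/\mathsf m,\qquad\phi=\psi+\nabla Q\,Y.\tag{2.3}$$
The translation modes $\partial_jQ$ are exactly those for which $\mathcal D_yV=0$.

### 2.3. Coercivity and elliptic estimates.

The next two lemmas are proved in Appendix A.

**Lemma 2.2 (Coercivity).** *For smooth, compactly supported, admissible $V$,*
$$\int\rho^{-2}|\mathcal D_yV|^2\lesssim-\int\rho^{-2}\mathbb L_Q[\mathcal D_yV,\mathcal D_yV],\qquad\overline{|\mathcal D_tV|^2}\lesssim\overline{\mathbb L_Q[\mathcal D_tV,\mathcal D_tV]}.$$
*The same inequalities hold for $\mathbb L_\infty$, with $\rho$ replaced by $r$ and with constants $C_d$. For the first of these, assume that $\mathcal D_yV$ has compact support in $\mathbb R^d\setminus\{0\}$.*

**Lemma 2.3 (Jacobi fields).** *The indicial roots of $H$ at infinity are real, and those in $(-\frac{d-2}2,\nu]$ belong to $\{-1,-\gamma,0\}$. Every smooth solution of $H\psi=0$ with $\psi=O(r^\nu)$ at infinity is a linear combination of the $\partial_jQ$, of $\Lambda Q$, and of the $\mathsf aQ$ with $\mathsf a$ a skew matrix. The operator $H$ has no eigenvalues.*

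Let $\Pi$ be the orthogonal projection of $d\times d$ matrices whose kernel consists of the symmetric traceless ones.

**Lemma 2.4 (Weighted elliptic estimate).** *Let $1\le m\le k$ and $b\in(-\frac{d-2}2,-\gamma)\setminus\{-1\}$, or let $m\in\{k-1,k\}$ and $b\in(0,\nu]$. Let $\|\mathbb M-\mathbb L_Q\|_{(k)}$ be small. Then every admissible $V$ with $\mathcal D_yV\in X^m_b(\mathbb R^d)$ satisfies, uniformly in $\lambda$,*
$$\|\mathcal D_yV\|_{X^m_b}\lesssim\|\operatorname{Div}(\mathbb M\mathcal D_yV)\|_{X^{m-1}_{b-2}}+\mathbf 1_{b>0}\,\lambda^{1-b}|\Pi\nabla\phi(0)|.$$

*Proof.* By scaling and absorption, we may take $\lambda=1$ and $\mathbb M=\mathbb L_Q$. After subtracting a constant from $Y$, we have $\psi_V\in X_b^{m+1}$ by Appendix B.

We use the theorem of Lockhart and McOwen [LM]. Suppose that a smooth second order elliptic system on $\mathbb R^d$ converges at infinity, with all scale invariant derivatives and at a power rate, to a dilation invariant one. Then it is Fredholm from $X_b^{m+1}$ to $X^{m-1}_{b-2}$, unless $b$ is the real part of an indicial root.

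By Lemmas 2.1 and 2.3 this applies to $H$. So $\|\psi_V-\psi_0\|_{X_b^{m+1}}\lesssim\|H\psi_V\|_{X^{m-1}_{b-2}}$ for some Jacobi field $\psi_0\in X_b^{m+1}$. By (2.3), the map $\psi_V\mapsto\mathcal D_yV$ is bounded from $X_b^{m+1}$ to $X^m_b$, and it annihilates translations.

If $b<-\gamma$, then $\psi_0$ is a translation and we are done. If $b>0$, the remaining part $\tau\Lambda Q+\mathsf aQ$ of $\psi_0$ is odd, so it contributes only to $\phi$. Its gradient at $0$ is $\tau I+\mathsf a$. Sobolev's inequality therefore bounds $|\tau|+|\mathsf a|$ by the right-hand side. ∎

### 2.4. Escape of energy from the core.

Take $\lambda=1$ and set
$$[\psi]_L^2=\inf_{c\in\mathbb R^d}\|\psi-\nabla Q\,c\|_{H^1(B_L)}^2+\|\psi_t\|_{L^2(B_L)}^2 .$$

**Lemma 2.5.** *Given $L,\eta>0$, for all sufficiently large $K$ every solution of $\psi_{tt}+H\psi=0$ with data in $H^1\times L^2$ satisfies*
$$\frac1K\int_0^K[\psi(t)]_L^2\,dt\le\eta\big(\mathcal Q(\psi(0))+\|\psi_t(0)\|^2\big).$$

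*Proof.* Normalize the conserved energy to be $1$. By Lemma 2.2 and Poincaré's inequality, $[\psi]_L\lesssim_L1$. Split $\psi$ spectrally according to $\sqrt H\le\xi$ or $\sqrt H>\xi$, where $\xi\ge1$.

For the high part, $\|\psi\|_{H^1}\lesssim1$ and $\|\psi\|_{L^2}\lesssim\xi^{-1}$. Let $X=\nabla\langle y\rangle$, so that $\nabla X\ge\langle y\rangle^{-3}I$. Integration by parts gives
$$\frac d{dt}\big\langle\psi_t,(X\cdot D+\tfrac12\operatorname{div}X)\psi\big\rangle=-\int\partial_iX_j\langle D_i\psi,D_j\psi\rangle+O(\xi^{-1}),$$
$$\frac d{dt}\big\langle\psi_t,\langle y\rangle^{-3}\psi\big\rangle=\int\langle y\rangle^{-3}(|\psi_t|^2-|D\psi|^2)+O(\xi^{-1}).$$
The time average of $[\psi]_L^2$ is thus $O_L(K^{-1}+\xi^{-1})$. Fix $\xi$ large.

For the low part, $\sqrt H\psi+i\psi_t$ evolves under $e^{-it\sqrt H}$. By Lemma 2.2, interior elliptic regularity and Rellich's theorem, $[\psi]_L$ is a compact seminorm of this vector. The RAGE theorem [CFKS, Section 5.4] states that, if $\mathsf A$ is self-adjoint without eigenvalues and $\mathsf C$ is compact, then
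$$\sup_{\|f\|=1}\frac1K\int_0^K\|\mathsf Ce^{-it\mathsf A}f\|^2dt\to0\quad\text{as }K\to\infty .$$
By Lemma 2.3 it applies to $\mathsf A=\sqrt H$. ∎

## 3. Proof of Theorems 1.1 and 1.2 assuming technical results.

### 3.1. Decomposition of the flow.

A *centring* of $\Phi$ on $[0,t_*]$ is a smooth radial function $Z$ on $[0,t_*]\times\overline{B_1}$ such that $U=(\varphi,Z)$ is admissible. In other words, $Z(t,r)$ is a zero of
$$\mathfrak z\longmapsto\overline{\Phi(t,\mathfrak z+\cdot)}(r).\tag{3.1}$$
This function is smooth in $(t,\mathfrak z,r)$ and even in $r$. So a continuous family of nondegenerate zeros is smooth in $(t,y)$.

Set $z=Z(t,0)$ and $v=\dot z$. We define $R\in SO(d)$ and $\lambda>0$ by the polar decomposition
$$\nabla\varphi(t,0)=R\,(\lambda^{-1}I+\Sigma)\,\Gamma_v,\qquad\Sigma\text{ symmetric and traceless}.\tag{3.2}$$
From now on, $\rho$ and all norms are formed with this $\lambda(t)$. Put
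$$\mu=A\lambda^\gamma,\qquad\varphi_*=R\,Q(\Gamma_vy/\lambda),\qquad J_*=(\varphi_*,\rho\nabla\varphi_*,0,0,v),\qquad W_j=\partial_t^jU\quad(j\ge1).$$
The pairs $W_j$ are admissible. We measure them with the weights
$$b_j=\min\Big\{-j\beta,\ \frac{k-j}{\sqrt2}-\frac{d-2}2\Big\},\qquad0\le j\le k .$$
Then $b_j=-j\beta$ for $j\le d+1$, $b_k=-\frac{d-2}2$, and $b_j\le b_{j+1}+1$. For $1\le j<k$ we have $b_j\in(-\frac{d-2}2,-\gamma)\setminus\{-1\}$; the factor $\sqrt2$ serves to avoid $-1$.

**Definition 3.1 (Trapped regime).** With norms on $B_1$, let
$$\mathcal E(t)=\|\mathcal DU-J_*\|_{X^k_\nu}+\sum_{j=1}^k\|\mathcal DW_j\|_{X^{k-j}_{b_j}}+|z|+|v|+|R-I|+\mu .$$
Put $\delta=\epsilon^{2/3}$. A smooth solution is *trapped* on $[0,t_*]$ if it has a centring for which $\mathcal E\le\delta$ there.

### 3.2. Preparation of the initial data.

**Lemma 3.2.** *For small $\epsilon$ there is a neighbourhood $\mathcal O_\epsilon$ of $\vec\Phi_\epsilon$, of radius at most $\epsilon^2$, whose solutions have the following properties.*

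*(i) A centring exists near $t=0$, and $\mathcal E(0)\lesssim\epsilon$ and $\mu(0)\simeq\epsilon$.*

*(ii) The solution exists, with bounded first derivatives, on $\{0\le t\le\frac14,\ |x|\ge t+\frac1{16}\}$.*

*(iii) If it is trapped on $[0,t_*]$ with $t_*\le\frac14$, then*
$$U=(\theta,0)+O(\epsilon)\quad\text{in }C^{k+3}\big([0,t_*]\times\{\tfrac12\le r\le1\}\big).\tag{3.3}$$

*Proof.* On $\{|x|\ge\frac1{16}\}$ the data equal $(\chi(x/L_*)x/|x|,0)+O(\epsilon)$ in $H^{4d}\times H^{4d-1}$. Take $L_*$ large. By scaling and finite speed of propagation, these limiting data have a smooth solution on the region in (ii), equal to $x/|x|$ for $|x|\le2$. Lipschitz dependence gives (ii). It also gives $\Phi=x/|x|+O(\epsilon)$ in $C^{k+3}$ on the part of that region where $|x|\le2$.

For the map $x/|x|$, the point $\mathfrak z=0$ is a nondegenerate zero of (3.1). In the trapped regime $|Z|\lesssim\delta$, so the implicit function theorem gives (3.3).

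For the data $\vec\Phi_\epsilon$, the same argument gives $U=(\theta,0)+O(\epsilon)$ at $t=0$, with time derivatives, for $\frac1{10}\le r\le1$. For $r<\frac18$ the solution is initially static, and $U=(Q_{\lambda_\epsilon},0)$. This proves (i) for $\vec\Phi_\epsilon$. At fixed $\epsilon$, the centring and $\mathcal E(0)$ depend continuously on the data, so (i) holds in a neighbourhood. ∎

### 3.3. Trapped solutions and conclusion of the theorems.

**Proposition 3.3 (Improved bounds).** *Let $\epsilon$ be small. If a solution with data in $\mathcal O_\epsilon$ is trapped on $[0,t_*]$, $t_*\le\frac14$, then on this interval*
$$\mathcal E+|\dot\mu|+|\dot R|+|\dot v|\lesssim\epsilon,\qquad|\dot\varphi-\dot\varphi_*|\lesssim\epsilon\rho^{\nu-\beta}\ \text{ on }B_{1/2}.$$

*Proof of Theorem 1.2, assuming Proposition 3.3.* Let $T$ be the supremum of the times $t_*\le\frac14$ for which the solution exists and is trapped on $[0,t_*]$. Since $|\dot\mu|\lesssim\epsilon$, the limit $\mu(T)$ exists.

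Suppose that $\mu(T)>0$. Then $\partial\Phi$ is bounded, so the solution extends past $T$. The differential of (3.1) at $Z$ is relatively $O(\epsilon)$-close to $\overline{\nabla Q_\lambda}$, so the centring extends as well. Since $\mathcal E\lesssim\epsilon\ll\delta$, this forces $T=\frac14$. In either case $T\gtrsim1$, because $\mu(0)\simeq\epsilon$.

Sobolev's inequality gives $|\mathcal DU-J_*|\lesssim\epsilon\rho^\nu$. In particular $|Z-z|\lesssim\epsilon r\rho^\nu$, and changing variables from $y$ to $x$ yields (1.2).

It remains to prove (1.3). For $\lambda\le r\le\frac12$, Proposition 3.3 and Lemma 2.1 give
$$\begin{aligned}|\varphi|-1&=-\mu\,|\Gamma_vy|^{-\gamma}(1+o(1))+O(\epsilon r^\nu),\\ \partial_t|\varphi|&=-\dot\mu\,|\Gamma_vy|^{-\gamma}(1+o(1))+O(\epsilon\mu r^{-\gamma})+O(\epsilon r^{\nu-\beta}),\end{aligned}\tag{3.4}$$
where $o(1)\to0$ as $\lambda/r\to0$. They also give $\big|\Lambda|\varphi|\big|\lesssim\epsilon r^{-\gamma}$.

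Take any sequence $\epsilon\to0$ and any data in $\mathcal O_\epsilon$. For fixed $r_0>0$, the bound $\mathcal E\lesssim\epsilon$ shows that $U=(\theta,0)+O(\epsilon)$ in $C^3$ on $r_0\le r\le1$. Hence, along a subsequence, $\epsilon^{-1}\overline{(|\varphi|-1)}$ converges in $C^2$ away from $r=0$ to a function $p(t,r)$. This function is also the limit of $\epsilon^{-1}\overline{(u-u_*)}$, where $(u,\omega)$ are the polar coordinates of $\Phi$. These satisfy
$$u_{tt}-\Delta u+gg'(u)\big(|\nabla\omega|^2-|\omega_t|^2\big)=0 .$$
Therefore $p_{tt}-\Delta p-\kappa r^{-2}p=0$ for $r>0$.

It follows that $\tilde h=r^\gamma p$ solves the radial wave equation in dimension $n_*>2$, with the same initial data as $h-1$. By (3.4) and the bound after it, $\tilde h_t$ and $r\tilde h_r$ are bounded. So the energy of $\tilde h-(h-1)$ is finite, and its flux through $\{r=r_0\}$ is $O(r_0^{n_*-2})\to0$. The energy identity gives $\tilde h=h-1$ for $r+t<1$.

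Now multiply (3.4) by $\epsilon^{-1}r^\gamma$, let $\epsilon\to0$, and then let $r\to0$. This proves (1.3). ∎

*Proof of Theorem 1.1.* Choose $\zeta$ and $T_0<\frac14$ such that $\zeta<1$ on $[0,T_0)$, $\zeta(T_0)=1$ and $\zeta'(T_0)>0$. Take $\mathcal O=\mathcal O_\epsilon$ with $\epsilon$ small.

Since $\mu>0$ on $[0,T)$, (1.3) gives $T\le T_0+o(1)<\frac14$. Hence $\mu(T)=0$. By (1.3) again, $T=T_0+o(1)$, and $\dot\mu\le-\frac12\epsilon\zeta'(T_0)$ near $T$.

The functions $z,v,R$ are Lipschitz, so they have limits at $T$. For fixed $r>0$, the function $\partial_t|\varphi|$ is Lipschitz in time near $T$. By (3.4), the upper and lower limits of $\dot\mu$ at $T$ differ by $O(\epsilon r^{\nu-\beta})$. As $r$ is arbitrary, $\dot\mu$ has a negative limit. Thus $A\lambda^\gamma\sim|\dot\mu(T)|(T-t)$, which is (i).

Item (ii) is part of Theorem 1.2. Item (iii) follows from (i), (ii) and Lemma 3.2(ii). ∎

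## 4. Control of the trapped regime.

This section proves Proposition 3.3, whose hypotheses are in force throughout. Note that $\delta^2\le\epsilon$. Errors produced by the cutoff $\chi$ are supported in $\{\frac12\le r\le1\}$ and are controlled by (3.3). We call them *exterior terms*.

### 4.1. The differentiated equations.

The bound $\mathcal E\le\delta$ and Sobolev's inequality give
$$\|\mathcal DU-J_Q\|_{(k)}\lesssim\delta,\qquad|\mathcal DW_1|\lesssim\delta\rho^{-\beta},\qquad|\mathcal DW_2|\lesssim\delta\rho^{-2\beta}.\tag{4.1}$$
Integrating $\nabla\ddot Z$ from $r=1$ shows that $|\dot v|\lesssim\delta$. Differentiating (3.2), we then obtain
$$|\dot\lambda|/\lambda+|\dot R|\lesssim\delta\lambda^{-\beta},\qquad|\dot\rho|/\rho+|\partial_t\mathcal DU|\lesssim\delta\rho^{-\beta}.\tag{4.2}$$

Write the Euler–Lagrange equations with $\rho=1$, differentiate them $j$ times in $t$, and restore $\rho$ by homogeneity. For all test pairs $V$, admissible or not, this gives
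$$\iint\rho^{-2}\mathcal G_j\cdot\mathcal DV=0,\qquad\text{and in particular}\qquad\operatorname{Div}\mathcal G_j=\rho^{-1}\mathcal G_{j+1}^{P_0}.\tag{4.3}$$
Here $\mathcal G_0=\mathcal L'(\mathcal DU)$, and for $j\ge1$,
$$\mathcal G_j=\mathbb L\,\mathcal DW_j+\mathcal N_j,\qquad\mathbb L=\mathcal L''(\mathcal DU).$$
The term $\mathcal N_j$ is a linear combination of the expressions
$$\mathcal L^{(n+1)}(\mathcal DU)[\mathcal DW_{j_1},\dots,\mathcal DW_{j_n},\,\cdot\,],\qquad n\ge2,\quad j_i\ge1,\quad\sum j_i=j.$$

At top order, set
$$W=(\phi,Y)=\chi W_k,\qquad\mathcal N=\chi\mathcal N_k,\qquad\mathcal G=\mathbb L\mathcal DW+\mathcal N,$$
$$E=\sup_{[0,t_*]}\int\rho^{-2}|\mathcal DW|^2,\qquad\mathcal M=\int_0^{t_*}\!\!\int\rho^{-2-\beta}|\mathcal DW|^2 .$$
Both $E$ and $\mathcal M$ are finite, since the solution is smooth and $\lambda>0$. By (4.3), every smooth pair $V=(\phi',Y')$ satisfies
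$$\int_0^t\!\!\int\rho^{-2}\mathcal G\cdot\mathcal DV=\Big[\int\rho^{-2}\mathcal G\cdot(0,0,0,\rho\phi',Y')\Big]_0^t+\int_0^t\!\!\int\mathcal F\cdot V,\tag{4.4}$$
where $\mathcal F=O(\epsilon)$ is an exterior term.

**Lemma 4.1 (Nonlinear terms).** *For $1\le j\le k$ we have $\|\mathcal N_j\|_{X^{k-j}_{b_j}}\lesssim\delta^2$. Moreover,*
$$\int\rho^{-2-2\beta}(|\mathcal N|+\rho|\nabla\mathcal N|)^2\lesssim\delta^4,\qquad\int_0^{t_*}\!\!\int\rho^{-2+\beta}|\dot{\mathcal N}|^2\lesssim\delta^2\mathcal M+\delta^4.$$

*Proof.* The sequence $b_j$ is concave and $b_0=0$, so $\sum b_{j_i}\ge b_{\sum j_i}$. The first bound follows from the product rule (B.2).

Next suppose that $1\le j_i\le k-1$ and $\sum j_i\le k+1$. At most one $j_i$ exceeds $d+1$. Hence
$$\sum b_{j_i}\ge\min\{0,\,b_k+2^{-1/2}\}-(k+1)\beta\ge b_k+\tfrac14 .$$
By (B.2), $\|\mathcal N_k\|_{X^1_{b_k+1/4}}\lesssim\delta^2$. Since $\|f\|_{X^0_{b_k}}=\|\rho^{-1}f\|_{L^2}$, this gives the second bound.

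Finally, $\dot{\mathcal N}_k$ consists of three kinds of terms:

- a multiple of $\mathcal L'''[\mathcal DW_1,\mathcal DW_k,\cdot]$, which is $O(\delta\rho^{-\beta}|\mathcal DW_k|)$;
- products of total order $k+1$ in which every $j_i\le k-1$;
- $\dot\rho/\rho$ times products like those in $\mathcal N_k$.

The first kind contributes $\delta^2\mathcal M+\delta^2\epsilon^2$. The other two are $O(\delta^2)$ in $X^0_{b_k}$, by (B.2) and (4.2). ∎

### 4.2. Local Morawetz control.

Let $e(t,L)=\int_{B_L}\rho^{-2}|\mathcal DW|^2$. We first transfer Lemma 2.5 to the moving core.

**Lemma 4.2.** *Given $L\ge1$ and $\eta>0$, there is $K\ge1$ such that, for small $\epsilon$,*
$$\int_0^{t_*}\lambda^{-\beta}e(t,L\lambda)\,dt\le\eta\int_0^{t_*}\lambda^{-\beta}e(t,K\lambda)\,dt+C_K(E+\delta^2\mathcal M+\delta^4).$$

*Proof.* Let $K\ge24L$. Fix $t_0$, and let $I=[t_0,t_0+K\lambda(t_0)/8]\cap[0,t_*]$. Translate and rescale so that $t_0=0$, $z(0)=0$ and $\lambda(0)=1$. By (4.1) and (4.2), $\Phi-Q$ and $Z$ are $O_K(\delta)$ in $C^2(I\times B_K)$.

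Let $c$ be the mean of $Y(0)$ over $B_K\setminus B_{K/8}$. Define a function of $(t,x)$, where $x=y+Z$, by
$$\psi=\phi-\nabla\Phi\,(Y-c).$$
By Section 2.2 and (4.4), $\psi$ solves the linearization of (1.1) at $\Phi$, with a source coming from $\mathcal N$. In the variables $(t,x)$ the principal part is exactly the flat wave operator. Hence
$$\psi_{tt}+H\psi=O_K(\delta)(|\psi|+|\partial\psi|)+O_K(|\mathcal N|+|\partial\mathcal N|).$$

Let $\psi^\circ$ solve $\psi^\circ_{tt}+H\psi^\circ=0$ with data $\chi(2x/K)(\psi,\psi_t)(0)$. Put $n=\int_{B_K}|\mathcal N|^2+|\partial\mathcal N|^2$. Finite speed of propagation and the standard energy inequality give, for $t\in I$,
$$\|(\psi-\psi^\circ,\psi_t-\psi_t^\circ)\|^2_{H^1\times L^2(B_{K/8})}\le C_K\Big(\delta^2e(0,K)+\int_In\Big).$$

We claim that the energy of $\psi^\circ$ is at most $Ce(0,K)$, with $C$ independent of $K$. Express $\phi$ and $Y-c$ in the variable $x$, and multiply them by $\chi(2x/K)$. This gives a pair $V$ with $\psi^\circ(0)=\psi_V+O_K(\delta\,e(0,K)^{1/2})$ in $H^1$. The first identity in (2.2) does not require admissibility. Together with Poincaré's inequality on the annulus, it bounds $\mathcal Q(\psi_V)$ by $Ce(0,K)$. The kinetic energy is bounded directly. This proves the claim, once $\delta$ is small in terms of $K$.

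Conversely, $W$ is admissible, so $\mathcal DW$ can be recovered from $\psi$ by taking spherical means in $y$, as in (2.3). The result is unchanged if we add $\nabla\Phi\,c'$ to $\psi$ for a constant $c'$. Since $\nabla\Phi=\nabla Q+O_K(\delta)$ in $C^1$, we get
$$e(t,L\lambda(t))\le C_L[\psi^\circ(t)]_{3L}^2+C_K\Big(\delta^2e(0,K)+\int_In\Big).$$
Given $\eta'>0$, choose $K$ by Lemma 2.5 and then take $\epsilon$ small. Undoing the scaling, with $\lambda_0=\lambda(t_0)$, we obtain
$$\frac1{K\lambda_0}\int_Ie(t,L\lambda)\,dt\le\eta'e(t_0,K\lambda_0)+\frac{C_K}{\lambda_0}\int_I\int_{B_{K\lambda_0}}\rho^{-2}(|\mathcal N|+\rho|\partial\mathcal N|)^2 .$$

Multiply by $\lambda_0^{-\beta}$ and integrate over $t_0\in[0,t_*]$. Since $K|\dot\lambda|\ll1$, the set of $t_0$ for which $t\in I$ lies in $[t-K\lambda(t)/4,t]$. It contains $[t-K\lambda(t)/16,t]$ when $t\ge K\lambda(0)$. The times $t<K\lambda(0)$ contribute at most $C_KE$ to the integral being estimated. Lemma 4.1 bounds the source term, and we take $\eta'$ to be a small absolute multiple of $\eta$. ∎

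Define the energy density
$$\mathbf e=\mathbb L[\mathcal D_tW,\mathcal D_tW]-\mathbb L[\mathcal D_yW,\mathcal D_yW].$$

**Proposition 4.3 (Local energy decay).** *If $\beta$ is small enough in terms of $d$ alone, then $\mathcal M\lesssim E+\epsilon^2$.*

*Proof.* For $K\ge1$, to be chosen last, put
$$w=(r^2+K^2\lambda^2)^{-\beta/2},\qquad\|f\|_w^2=\int w\rho^{-2}|f|^2,\qquad\varpi=\delta+(\lambda/\rho)^\gamma .$$
In this proof, constants depend on $K$ only where indicated, and $\epsilon$ is so small that $K|\dot\lambda|\le1$. By Lemma 2.1 and (4.1),
$$|\mathbb L-\mathbb L_\infty|+|\Lambda\mathbb L|\le C\varpi,\qquad\rho|\partial w|\le2\beta w,\qquad(K\rho)^{-\beta}\le w\le\rho^{-\beta}.\tag{4.5}$$
We write $\mathrm{Err}$ for any quantity bounded by
$$C_d\beta\|\mathcal DW\|_w^2+C\|\varpi^{1/2}\mathcal DW\|_w^2.$$

*Step 1: The multiplier.* Let $c=\frac{d-1}2$, and use in (4.4) the pair
$$V=\Big(w(\Lambda+c)\phi,\ \ w\Lambda Y+(c-1)\tilde Y\Big),\qquad\tilde Y=-\int_r^\infty w\,Y_r\,dr'.$$
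We have $\nabla\tilde Y=w\nabla Y$ and
$$\partial_t\tilde Y=w\dot Y+\int_r^\infty(w_r\dot Y-\dot wY_r)\,dr'.$$
Apply Hardy's inequality (B.1) with the weight $w^{-1}\rho^{-2}r^d$, whose logarithmic derivative is at least $d-2\ge1$. By (4.5), the last integral divided by $w$ has $\|\cdot\|_w$ norm at most $C_d\beta\|\mathcal DW\|_w$.

Using also $\nabla\Lambda=(\Lambda+1)\nabla$ and $\Lambda\rho=\rho-\lambda^2/\rho$, we find
$$\mathcal DV=w\Big\{(\Lambda+c)\mathcal DW-\mathcal D_tW+\mathcal R+O(\lambda^2\rho^{-2}|\mathcal DW|)\Big\},\qquad\|\mathcal R\|_w\le C_d\beta\|\mathcal DW\|_w.\tag{4.6}$$

*Step 2: The virial identity.* Integration by parts and (4.5) give
$$\int w\rho^{-2}\mathbb L[\mathcal DW,\Lambda\mathcal DW]=-\frac{d-2}2\int w\rho^{-2}\mathbb L[\mathcal DW,\mathcal DW]+\mathrm{Err}.$$
Now $c-\frac{d-2}2=\frac12$, and $\frac12\mathbb L[\mathcal DW,\mathcal DW]-\mathbb L[\mathcal DW,\mathcal D_tW]=-\frac12\mathbf e$. Therefore
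$$\int\rho^{-2}\mathbb L[\mathcal DW,\mathcal DV]=-\frac12\int w\rho^{-2}\mathbf e+\mathrm{Err}.$$

In the term of (4.4) containing $\mathcal N$, move $\Lambda$ onto $\mathcal N$. By Lemma 4.1 this term is $O(\delta^2\mathcal M^{1/2})$. Since $w\rho\lesssim1$, and by (B.1) for $\tilde Y$, the boundary terms and the exterior term are $O(E+\epsilon^2)$. Thus
$$\int_0^{t_*}\!\!\int w\rho^{-2}\mathbf e\le\int_0^{t_*}\mathrm{Err}\,dt+C(E+\epsilon^2+\delta^2\mathcal M^{1/2}).\tag{4.7}$$

*Step 3: Positivity outside the core.* Put $\tilde w=w^{1/2}(1-\chi(y/\lambda))$. At the cost of $\mathrm{Err}$, we may replace $w$, $\mathbb L$, $\rho$ in $\int w\rho^{-2}\mathbf e$ by $\tilde w^2$, $\mathbb L_\infty$, $r$.

The second inequality of Lemma 2.2 for $\mathbb L_\infty$ controls the time derivatives. For the rest, apply the first inequality to the admissible pair
$$\Big(\tilde w\phi,\ -\int_r^\infty\tilde w\,Y_r\,dr'\Big).$$
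Its $\mathcal D_y$ differs from $\tilde w\,\mathcal D_yW$ only by the term $r\phi\nabla\tilde w$, and $r|\nabla\tilde w|\le w^{1/2}(\beta+C\mathbf 1_{r\le\lambda})$. Hence
$$\int w\rho^{-2}\mathbf e\ge c_d\|\mathcal DW\|_w^2-\mathrm{Err}.$$
We now fix $\beta=\beta(d)$ so small that the terms $C_d\beta\|\mathcal DW\|_w^2$ are absorbed. Then (4.7) becomes
$$\int_0^{t_*}\|\mathcal DW\|_w^2\,dt\le C\int_0^{t_*}\|\varpi^{1/2}\mathcal DW\|_w^2\,dt+C(E+\epsilon^2+\delta^2\mathcal M^{1/2}).$$

*Step 4: The core.* For any $L\ge1$,
$$\|\varpi^{1/2}\mathcal DW\|_w^2\le(\delta+L^{-\gamma})\|\mathcal DW\|_w^2+2(K\lambda)^{-\beta}e(t,L\lambda),$$
$$(K\lambda)^{-\beta}e(t,K\lambda)\le2\|\mathcal DW\|_w^2 .$$
Choose $L$ large and $\eta$ small in terms of $C$, which does not depend on $K$. Then take $K$ from Lemma 4.2. The factor $K^{-\beta}$ is the same in the two inequalities, so the core term is absorbed. By (4.5) we are left with
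$$\mathcal M\le C_K(E+\epsilon^2+\delta^2\mathcal M^{1/2}+\delta^2\mathcal M).$$
This proves the proposition for small $\epsilon$. ∎

### 4.3. Control of the time derivatives.

**Proposition 4.4.** *For $1\le j\le k$ we have $\|\mathcal DW_j\|_{X^{k-j}_{b_j}}+\|\mathcal G_j\|_{X^{k-j}_{b_j}}\lesssim\epsilon$.*

*Proof.* By Lemma 4.1, it suffices to estimate $\mathcal DW_j$.

*The case $j=k$.* Take $V=\dot W$ in (4.4). By (4.2), $\mathcal D\dot W=\partial_t\mathcal DW+O(\delta\rho^{-\beta}|\mathcal DW|)$. Integrating by parts in time, we get
$$\Big|\frac d{dt}\int\rho^{-2}\big(\tfrac12\mathbf e-\mathcal N\cdot\mathcal D_yW\big)\Big|\lesssim\int\rho^{-2}\Big(\delta\rho^{-\beta}|\mathcal DW|+|\dot{\mathcal N}|+\rho^{-\beta}|\mathcal N|\Big)|\mathcal DW|+\epsilon E^{1/2}.$$
Since $|\mathbb L-\mathbb L_Q|\lesssim\delta$, Lemma 2.2 gives $\int\rho^{-2}\mathbf e\simeq\int\rho^{-2}|\mathcal DW|^2$. Using $\mathcal E(0)\lesssim\epsilon$ and Lemma 4.1, we conclude that
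$$E\lesssim\epsilon^2+\delta\mathcal M+\delta^2\mathcal M^{1/2}.$$
Proposition 4.3 then yields $E\lesssim\epsilon^2$. With (3.3), this is the claim for $j=k$.

*The case $1\le j<k$.* Assume the claim for $j+1$. We have $\mathcal D_tW_j=(0,0,0,\rho\,\partial_t^{j+1}\varphi,\partial_t^{j+1}Z)$, and $b_j\le b_{j+1}+1$. By Hardy's inequality for $\partial_t^{j+1}Z$ and (3.3),
$$\|\mathcal D_tW_j\|_{X^{k-j}_{b_j}}\lesssim\epsilon .$$
Equation (4.3) reads
$$\operatorname{Div}(\mathbb L_Q\mathcal D_yW_j)=\rho^{-1}\mathcal G_{j+1}^{P_0}-\operatorname{Div}\big(\mathbb L_Q\mathcal D_tW_j+(\mathbb L-\mathbb L_Q)\mathcal DW_j+\mathcal N_j\big).$$
The right-hand side is $O(\epsilon+\delta^2)$ in $X^{k-j-1}_{b_j-2}$. Lemma 2.4, applied to $\chi W_j$, gives $\|\mathcal D_yW_j\|_{X^{k-j}_{b_j}}\lesssim\epsilon$. ∎

### 4.4. Modulation equations and conclusion of Proposition 3.3.

*The centre.* Proposition 4.4 gives $|\nabla\dot Z|+|\nabla\ddot Z|\lesssim\epsilon\rho^{-2\beta}$. Integrating from $r=1$ and using (3.3), we obtain $|v|+|\dot v|\lesssim\epsilon$, and hence $|z|\lesssim\epsilon$. Integrating from $r=0$ instead, and using $\nu<1-2\beta$, we obtain
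$$\|(\rho\dot\varphi,\dot Z-v)\|_{X^k_\nu}+\|(\rho\ddot\varphi,\ddot Z-\dot v)\|_{X^{k-1}_\nu}\lesssim\epsilon.\tag{4.8}$$

*The scale and the rotation.* At each time, $J_*$ is the jet of an exact travelling solution. Therefore $\operatorname{Div}\mathcal L'(J_*)=0$ on $\mathbb R^d$. Differentiating with respect to the parameters gives
$$\operatorname{Div}(\mathbb L_*J_*')=0,\qquad\mathbb L_*=\mathcal L''(J_*),\qquad J_*'=(\dot\varphi_*,\rho\nabla\dot\varphi_*,0,0,\dot v).$$
Note that $\|\mathbb L_*-\mathbb L_Q\|_{(k)}\lesssim\delta$ on all of $\mathbb R^d$.

Since $\varphi_*$ is odd, the pair
$$V=(\phi',Y')=(\chi\dot\varphi-\dot\varphi_*,\ \chi\dot Z)$$
is admissible on $\mathbb R^d$. We do not cut off $\dot\varphi_*$. It is bounded at each time, with all its scale invariant derivatives, so $\mathcal D_yV\in X^{k-1}_{\nu-\beta}(\mathbb R^d)$. By (4.3), up to exterior terms,
$$\operatorname{Div}(\mathbb L_*\mathcal D_yV)=\chi\rho^{-1}\mathcal G_2^{P_0}+\operatorname{Div}\Big(\chi(\mathbb L_*-\mathbb L)\mathcal DW_1-\mathbb L_*\big(0,0,0,\chi\rho\ddot\varphi,\chi\ddot Z-\dot v\big)\Big).$$
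The trapped regime gives $\|\mathbb L_*-\mathbb L\|_{X^k_\nu(B_1)}\lesssim\delta$. By Proposition 4.4 and (4.8), the right-hand side is therefore $O(\epsilon)$ in $X^{k-2}_{\nu-\beta-2}(\mathbb R^d)$.

By (3.2), $\nabla\phi'(0)=\partial_t(R\Sigma\Gamma_v)$. Here $\Pi\dot\Sigma=0$, $|\Sigma|\lesssim\delta\lambda^{\nu-1}$ and $|R-I|+|v|\le\delta$. With (4.2), this gives
$$\lambda^{1-\nu+\beta}|\Pi\nabla\phi'(0)|\lesssim\delta\lambda^{1-\nu+\beta}|\nabla\phi'(0)|+\delta^2\lesssim\delta\|\mathcal D_yV\|_{X^{k-1}_{\nu-\beta}}+\delta^2 .$$
Lemma 2.4 with $\mathbb M=\mathbb L_*$ now yields $\|\mathcal D_yV\|_{X^{k-1}_{\nu-\beta}(\mathbb R^d)}\lesssim\epsilon$.

On $B_{1/2}$, this implies $|\dot\varphi-\dot\varphi_*|\lesssim\epsilon\rho^{\nu-\beta}$. On $\{1\le r\le2\}$, it implies $|\dot\varphi_*|\lesssim\epsilon$. There, by Lemma 2.1,
$$\dot\varphi_*=\dot RR^{-1}\varphi_*-\dot\mu\,|\Gamma_vy|^{-\gamma}(1+o(1))\frac{\varphi_*}{|\varphi_*|}+O(|\dot v|).$$
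The first two terms are orthogonal, so $|\dot R|+|\dot\mu|\lesssim\epsilon$. Integrating in time gives $|R-I|+\mu\lesssim\epsilon$.

*The remainder.* Let $W_0=(\varphi-\varphi_*,Z-z)$. By (3.3) and the bounds just proved, $W_0=O(\epsilon)$ in $C^{k+3}$ in space on $\{\frac12\le r\le1\}$. Write
$$\mathcal G_0-\mathcal L'(J_*)=\mathbb M(\mathcal DU-J_*),\qquad\mathbb M=\int_0^1\mathcal L''\big(J_*+s(\mathcal DU-J_*)\big)ds.$$
Then $\|\mathbb M-\mathbb L_Q\|_{(k)}\lesssim\delta$, and (4.3) gives
$$\operatorname{Div}(\mathbb M\mathcal D_yW_0)=\rho^{-1}\mathcal G_1^{P_0}-\operatorname{Div}\big(\mathbb M(0,0,0,\rho\dot\varphi,\dot Z-v)\big).$$
The right-hand side is $O(\epsilon)$ in $X^{k-1}_{\nu-2}$. Also,
$$\lambda^{1-\nu}|\Pi\nabla(\varphi-\varphi_*)(0)|=\lambda^{1-\nu}|\Pi(R\Sigma\Gamma_v)|\lesssim\delta^2.$$
Lemma 2.4, applied to $\chi W_0$, gives $\|\mathcal D_yW_0\|_{X^k_\nu}\lesssim\epsilon$. Together with (4.8), this bounds $\mathcal DU-J_*$.

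Every term of $\mathcal E$ is now $O(\epsilon)$, and Proposition 3.3 is proved. ∎

## Appendix A. Coercivity of the second variation.

Take $\lambda=1$ and $n=d-1$. Write $\psi=p\,\partial_u+g^{-1}\xi$ with $\xi$ tangent to $\mathbb S^n$, and evaluate $g,g',f'$ along the profile $u(r)$. Below, $\nabla_\theta$ is the connection of the unit sphere.

The angular covariant derivative of $\psi$ has components $\nabla_\theta p-g'\xi$ and $\nabla_\theta\xi+g'pI$. The sectional curvatures of $N_a$ are $-g''/g$ and $(1-g'^2)/g^2$. Hence
$$\mathcal Q(\psi)=\int p_r^2+|\xi_r|^2+\frac1{r^2}\Big(|\nabla_\theta p|^2+f'p^2+|\nabla_\theta\xi|^2+(\mathsf v-d+2)|\xi|^2-4g'\nabla_\theta p\cdot\xi\Big)dy,$$
where
$$\mathsf v=ng'^2+\frac{r^2u_r^2g''}g=\frac{r^2\Delta(g\circ u)}g.$$

Let $\mathcal Y_\ell$ be a normalized spherical harmonic with eigenvalue $\sigma_\ell=\ell(\ell+d-2)$. The Hodge decomposition splits $\mathcal Q$ into orthogonal sectors, in which the bracket reduces to the following potentials.

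(a) For $p=P(r)$ and $\xi=0$, the potential is $f'P^2$.

(b) For $p=0$ and $\xi$ equal to $S(r)$ times a divergence-free vector harmonic of degree $\ell\ge1$, it is $\big((\ell-1)(\ell+n)+\mathsf v\big)S^2$.

(c) For $p=P\mathcal Y_\ell$ and $\xi=S\,\nabla_\theta\mathcal Y_\ell/\sqrt{\sigma_\ell}$ with $\ell\ge1$, it is
$$(\sigma_\ell+f')P^2+(\sigma_\ell-2(d-2)+\mathsf v)S^2-4g'\sqrt{\sigma_\ell}\,PS .$$

As $r\to\infty$, the quantities $g'$, $\mathsf v$ and $f'+\kappa$ are $O(r^{-\gamma})$.

*Proof of Lemma 2.2.* We have $\mathbb L_Q[\mathcal D_tV,\mathcal D_tV]=\rho^2\Omega(Q)|\dot\phi-\nabla Q\dot Y|^2$. The second inequality follows from (2.3), and the same argument applies to $\mathbb L_\infty$.

For the first inequality, it suffices to write $\psi=\phi'-\nabla Q\,Y'$ with $Y'$ radial and
$$\int|\nabla\phi'|^2+\rho^{-2}|\nabla Y'|^2\lesssim\mathcal Q(\psi).$$
Indeed, $Y=Y'-\overline{\phi'}/\mathsf m$ by (2.3), and Hardy's inequality then bounds $\mathcal D_yV$. Also, $\mathcal Q(\psi)\ge c\int|\nabla\psi|^2-C\int r^{-2}|\psi|^2$. So in any sector where $\mathcal Q\gtrsim\int r^{-2}|\psi|^2$, we may take $Y'=0$.

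In (a), this bound follows from Hardy's inequality, because $f'\ge-\kappa>-\frac1{40}$.

In (b) with $\ell=1$, put $S=g\alpha$. The form becomes $\int g^2\alpha_r^2r^{d-1}dr$. Since $g$ increases with $r$, (B.1) shows that it controls $\int S^2r^{d-3}dr$. Higher $\ell$ only add a positive term.

In (c) with $\ell=1$, translations provide the positive solution $(P_1,S_1)=(u_r,\sqrt n\,g/r)$, where $P_1\simeq\langle r\rangle^{-1-\gamma}$ and $S_1\simeq\langle r\rangle^{-1}$. Substituting $P=P_1\alpha_1$ and $S=S_1\alpha_2$ turns the form into
$$\int_0^\infty\Big(P_1^2(\alpha_1')^2+S_1^2(\alpha_2')^2+\frac{2\sqrt n\,g'}{r^2}P_1S_1(\alpha_1-\alpha_2)^2\Big)r^{d-1}dr\ \ge0.\tag{A.1}$$
Put $\alpha=\alpha_1-\alpha_2$. Since $P_1\lesssim S_1$ and $g'>0$, (A.1) controls
$$\int_0^\infty P_1^2(\alpha')^2r^{d-1}dr+\int_0^2\alpha^2r^{d-3}dr.$$
Because $d-4-2\gamma\ne0$, Hardy's inequality on $[1,\infty)$ then controls $\int P_1^2\alpha^2r^{d-3}dr$. Now $\psi$ is the sum of $\alpha_2$ times a translation mode and of $\phi'=P_1\alpha\,\mathcal Y_1\partial_u$. This is the required decomposition.

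In (c) with $\ell\ge2$, we use $g'\le1$. The potential exceeds the one for $\ell=1$ by at least
$$(\sqrt{\sigma_\ell}-\sqrt n)(\sqrt{\sigma_\ell}+\sqrt n-2)(P^2+S^2)\ge c_d(P^2+S^2).$$
With (A.1), this completes the proof for $\mathbb L_Q$.

For $\mathbb L_\infty$ we have $g'=\mathsf v=0$ and $f'=-\kappa$, so $p$ and $\xi$ decouple. Hardy's inequality applies with constants $C_d$ to every component except $S$ in (c) with $\ell=1$. For that component, the form is $\int S_1^2(\alpha_2')^2r^{d-1}dr$ with $S_1=\sqrt n/r$. This proves the inequality for $V\in C_c^\infty(\mathbb R^d\setminus\{0\})$.

Finally, both sides involve $Y$ only through $Y_r$. The functions in $C_c^\infty(0,\infty)$ with zero integral are dense in $L^2(r^{d-3}dr)$. So it is enough that $\mathcal D_yV$ have compact support away from $0$. ∎

*Proof of Lemma 2.3.* The indicial roots solve $s(s+d-2)=\sigma$, where $\sigma$ is one of the limiting potentials
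$$\sigma_\ell-\kappa\ \ (\ell\ge0),\qquad(\ell-1)(\ell+n)\ \ (\ell\ge1),\qquad\sigma_\ell-2(d-2)\ \ (\ell\ge1).$$
These numbers are at least $1$, except for $-\kappa$, $0$ and $-(d-3)$. The exceptions give the pairs of roots $\{-\gamma,\gamma+2-d\}$, $\{0,2-d\}$ and $\{-1,3-d\}$. If $\sigma\ge1$, one root exceeds $\nu$ and the other is less than $2-d$. This proves the first assertion.

In each sector, $H\psi=0$ is a system of ODEs whose coefficients converge exponentially in $\log r$. The growth exponents of its solutions are therefore the indicial roots [CL, Chapter 13].

A smooth Jacobi field which is $O(r^{2-d-\eta})$ for some $\eta>0$ must vanish. Indeed,
$$\mathcal Q(\chi(\cdot/L)\psi)=\int\Omega(Q)|\nabla(\chi(\cdot/L))|^2|\psi|^2\to0\quad\text{as }L\to\infty.$$
So $\psi$ is a translation by Lemma 2.2, and nonzero translations decay only like $1/r$. This excludes all sectors whose limiting potentials are at least $1$.

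In (a), and in (b) with $\ell=1$, the regular solution of the scalar ODE is unique up to a factor. It gives $\Lambda Q$ and $\mathsf aQ$ respectively.

In (c) with $\ell=1$, the solution space has dimension four and carries the symplectic Wronskian form. Suppose that there were two independent regular solutions of size $O(r^\nu)$. Their Wronskian vanishes at $r=0$, so they span a Lagrangian plane.

Let $s_+>\nu$ be the positive root for $\sigma=\sigma_1-\kappa$, and take a nonzero solution with exponent $2-d-s_+$. Evaluating the Wronskian at infinity shows that this solution is orthogonal to the plane. It therefore lies in the plane and is regular, which we have just excluded. So only the translations remain.

Finally, $H\ge0$. None of the Jacobi fields just found is in $L^2$, so $0$ is not an eigenvalue. For a positive eigenvalue, each sector gives an oscillatory ODE system with an $O(r^{-2})$ potential, which has no nonzero solution in $L^2$ at infinity. ∎

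## Appendix B. Weighted inequalities.

If a positive weight satisfies $r\omega'\ge c\,\omega$ with $c>0$, then integration by parts and the Cauchy–Schwarz inequality give
$$\int_0^\infty\Big|\int_r^\infty G\,\frac{dr'}{r'}\Big|^2\omega\,\frac{dr}r\le\frac4{c^2}\int_0^\infty|G|^2\omega\,\frac{dr}r.\tag{B.1}$$
The analogous inequality holds for $r\omega'\le-c\,\omega$, with the inner integral taken from the left endpoint. For radial $Y$ and $b<0$, it follows that, uniformly in $\lambda\le1$,
$$\|Y\|_{X^0_b(B_1)}\lesssim\|\nabla Y\|_{X^0_{b-1}(B_1)}+|Y(1)|.$$
It also follows that, if $b\ne0$ and $\nabla Y\in X^0_{b-1}(\mathbb R^d)$, then $Y$ differs from an element of $X^0_b$ by a constant.

The remaining facts follow by rescaling the balls $\{|y-y_0|<\rho(y_0)/2\}$ to unit size. We have $|f|\lesssim\rho^b\|f\|_{X^m_b}$ for $m>d/2$. Multiplication by $f$ is bounded on $X^m_b$ for $m\le k$, with norm $O(\|f\|_{(k)})$. This applies in particular to smooth functions of $\mathcal DU$ in the trapped regime.

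Recall that $H^{s_1}\cdot H^{s_2}\subset H^s$ when $0\le s\le\min(s_1,s_2)$ and $s_1+s_2-s>d/2$. Since $k-1>d/2$, induction on the number of factors gives
$$\Big\|\prod_if_i\Big\|_{X^m_{\sum c_i}}\lesssim\prod_i\|f_i\|_{X^{k-j_i}_{c_i}}\tag{B.2}$$
whenever $j_i\ge1$, $0\le m\le k-\max j_i$ and $m+\sum j_i\le k+1$.
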